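\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[top=3cm,bottom=2cm]{geometry}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}[1]{\mathcal{#1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{Uniqueness and Nonuniqueness for the Stefan Problem and the Porous Medium Equation with Measurable Conductivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We study the uniqueness of finite energy weak solutions of $z_t=\dv(A(x,t)\nabla\phi(z))$ when the uniformly elliptic matrix $A$ is only bounded and measurable. For the multiphase Stefan problem we prove uniqueness and $L_1$-contraction in every dimension, with no assumption on the free boundaries. For the porous medium and fast diffusion equations, $\phi(z)=|z|^{m-1}z$, uniqueness is false: for every $m\ne1$ and every dimension $d\ge2$, the homogeneous Dirichlet problem can have two bounded nonnegative solutions. For symmetric matrices the critical exponent is $2$. Uniqueness holds if $m<2$ and fails if $m>2$, $d\ge2$; the endpoint is left open. The uniqueness proofs extract a Stefan condition on arbitrary level sets from the enthalpy formulation. The counterexamples come from oscillations of $A$ which make a warmer solution lose less heat through the boundary than a colder one.

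\section{Description of Main Results}
\subsection{Introduction and Motivation}
Let a medium fill a bounded domain $\Omega\subset\R^d$ and change its phase at the temperatures $v^1<\dots<v^J$. In $D=\Omega\times(0,T)$ the temperature $v$ obeys
\begin{align}
\beta(v)v_t-\dv(A(x,t)\nabla v)&=0&&\text{where } v\ne v^1,\dots,v^J,\label{heat}\\
[A\nabla v]\cdot n&=-\gamma_jV_n&&\text{on the interface } v=v^j.\label{stefan}
\end{align}
Here $\beta$ is the heat capacity, $A$ is the conductivity and $\gamma_j$ is a latent heat. The normal $n$ points to the warm side, $V_n$ is the normal velocity, and $[\,\cdot\,]$ is the jump in the direction of $n$. Let $b$ be the increasing graph with $b'=\beta$ and with jumps $\gamma_j$ at $v^j$, and let $\phi$ be its inverse. For the enthalpy $z\in b(v)$, conditions \eqref{heat}, \eqref{stefan} become one equation:
\begin{equation}\label{pde}
z_t=\dv\big(A(x,t)\nabla\phi(z)\big)\quad\text{in }D.
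\end{equation}
The choice $\phi(z)=|z|^{m-1}z$ gives the porous medium equation for $m>1$ and the fast diffusion equation for $m<1$.

In a heterogeneous medium whose structure changes with time, there is no reason for $A$ to be regular. The energy estimate does not require regularity, and the theory of continuity and of Harnack inequalities is developed for measurable coefficients \cite{DiB,DGV}. This leads to the following question.

\medskip
\noindent{\bf Uniqueness Problem.} Let $A(x,t)$ be bounded, measurable and uniformly elliptic. Is a finite energy weak solution of \eqref{pde} determined by its initial and boundary data?
\medskip

The weak formulation and the first uniqueness theorems are due to Kamenomostskaya and Oleinik \cite{Kam,Ole}; see also \cite{LSU,BC}, and \cite{PV} for a recent comparison theorem. Their duality method needs second derivatives of the solution of a conjugate problem. Alt and Luckhaus \cite{AL} proved uniqueness for symmetric $A$ under a one-sided bound on $A_t$. Comparison is also known for solutions with $z_t\in L_1$ \cite{Bam,AL}. Otto \cite{Otto} removed this assumption by doubling the time variable; see \cite{Car,BP} for discontinuous $b$. That method requires an elliptic part which does not depend on $t$. If $\phi$ is smooth and $\phi'>0$, one can test with an approximate sign of $z_1-z_2$, as in \cite{Art}. For nonnegative solutions of equations with power nonlinearities, B\"ogelein and Strunk \cite{BS} obtained comparison when the lateral data are strictly positive. None of these results covers a singular $b$ together with a conductivity that is rough in time. To our knowledge the problem has been open for the Stefan problem and for the porous medium equation alike.

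Our setting follows the treatment of the multiphase Stefan problem by Abdulla and Poggi \cite{AP}. They work in a fixed domain, let the phase boundaries be level sets of arbitrary structure, and keep the Stefan condition inside an integral identity. Solutions arise from regularized problems through an $L_\infty$ bound and an energy estimate, and uniqueness identifies the limit. Our results relate to this scheme in two ways. First, we show that the identity alone gives \eqref{stefan} on every level set, as an equality of measures, and that this equality is enough to compare two solutions. Second, we exhibit two regularizations of the porous medium equation which obey the same two estimates and have different limits.

Several tools are borrowed. Lemma~\ref{renorm}(i) is the usual integration by parts formula \cite{AL,Car}. Lemmas~\ref{diffuse} and \ref{kato} are modelled on the theory of diffuse measures \cite{PPP} and on Kato's inequality for measures \cite{BPo}. Chmaycem, Jazar and Monneau \cite{CJM} found functionals $\int|z_1^\alpha-z_2^\alpha|^p$ which decrease along nonnegative solutions of $z_t=\Delta z^m$, $0<m<2$. Our proof for $m<2$ uses a pointwise computation of the same kind, with different functionals suited to solutions that change sign. The counterexamples use Taylor dispersion \cite{Tay} and the perturbed test function method \cite{Ev}.

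Sections~\ref{s:not}--\ref{s:res} contain the notation, the definition of a weak solution and the theorems. In Section~\ref{s:pre} we construct the heat fluxes on the level sets. Section~\ref{s:kato} compares two solutions inside one phase, and Section~\ref{s:uniq} combines the phases to prove uniqueness. The counterexamples are built in Section~\ref{s:non}.

\subsection{Notation of Function Spaces}\label{s:not}
$V$ is $H^1_0(\Omega)$ for the homogeneous Dirichlet problem and $H^1(\Omega)$ for the homogeneous Neumann problem.

\smallskip\noindent
$\m T_1$ is the set of bounded $\varphi\in L_2(0,T;H^1(\Omega))$ which have $\varphi_t\in L_1(D)$ and vanish for $t$ near $0$ and $T$. We put $\m T=\m T_1\cap L_2(0,T;V)$.

\smallskip\noindent
$\m W$ is the set of bounded $\psi\in L_2(0,T;V)$ for which there are $F\in L_2(D)^d$ and $g\in L_1(D)$ with
\[
\int_D(-\psi\varphi_t+F\cdot\nabla\varphi-g\varphi)=0\qquad\text{for all }\varphi\in\m T .
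\]
In this case we write $\psi_t=\dv F+g$.

\smallskip\noindent
$[f]_\ep(x,t)=\ep^{-1}\int_t^{t+\ep}f(x,s)\,ds$ is the Steklov average. We fix a smooth nondecreasing function $S$ with $S=0$ on $(-\infty,0]$ and $S=1$ on $[1,\infty)$.

\subsection{Weak Formulation}
The matrix $A$ is measurable and, for some $a_0>0$,
\begin{equation}\label{ell}
A\xi\cdot\xi\ge a_0|\xi|^2,\qquad |A|\le a_0^{-1}\quad\text{a.e. in }D.
\end{equation}
The phases are $I_j=(v^j,v^{j+1})$, $j=0,\dots,J$, where $v^0=-\infty$ and $v^{J+1}=\infty$. We assume that $\gamma_j\ge0$, that $0\in b(0)$ and that $b$ maps onto $\R$. We consider two kinds of heat capacity.
\begin{itemize}
\item[(S)] On each bounded part of each $I_j$, the function $\beta$ is Lipschitz and has a positive lower bound.
\item[(P$_m$)] $J=1$, $v^1=0$ and $\beta(v)=m^{-1}|v|^{1/m-1}$.
\end{itemize}
Condition (S) describes the multiphase Stefan problem. Condition (P$_m$) with $\gamma_1=0$ means that $\phi(z)=|z|^{m-1}z$. In both cases $\phi$ is continuous and nondecreasing.

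\medskip
\noindent{\bf Definition.} A function $z\in L_\infty(D)$ is a \emph{weak solution} of \eqref{pde} with datum $z_0\in L_\infty(\Omega)$ if $v=\phi(z)\in L_2(0,T;V)$ and
\begin{equation}\label{weak}
\int_D(-z\varphi_t+A\nabla v\cdot\nabla\varphi)=\int_\Omega z_0\,\varphi(\cdot,0)
\end{equation}
for all $\varphi\in H^1(0,T;V)$ with $\varphi(\cdot,T)=0$.
\medskip

The sets $\{v=v^j\}$ may have positive measure. We assume neither continuity of $v$ nor integrability of $v_t$.

\subsection{Formulation of the Main Results}\label{s:res}
\begin{theorem}\label{T1}
Assume \eqref{ell} and {\rm(S)}. Any two weak solutions $z_1,z_2$ with data $z_{0,1},z_{0,2}$ satisfy
\begin{equation}\label{contr}
\int_\Omega(z_1-z_2)^+(x,t)\,dx\le\int_\Omega(z_{0,1}-z_{0,2})^+\,dx\quad\text{for a.e. }t\in(0,T).
\end{equation}
In particular, the weak solution is unique.
\end{theorem}

\begin{theorem}\label{T2}
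Assume \eqref{ell} and {\rm(P$_m$)} with $0<m<2$, and let $A$ be symmetric. Then \eqref{contr} holds, and the weak solution is unique.
\end{theorem}

Both proofs split $z$ into the sensible heats of the phases and the latent heats. Each part satisfies an equation with measures on the interfaces. We find one multiplier that serves for all parts on the set where the two temperatures agree. The measures then cancel in the sum.

\begin{theorem}\label{T3}
Let $d\ge2$, $m>0$, $m\ne1$. There are a smooth bounded domain $\Omega\subset\R^d$, a time $T>0$, a matrix $A\in C^\infty(\Omega\times[0,T])$ satisfying \eqref{ell}, and a datum $z_0\in C(\overline\Omega)\cap C^\infty(\Omega)$, positive in $\Omega$ and zero on $\partial\Omega$, such that
\[
z_t=\dv(A\nabla z^m)\ \text{ in }D,\qquad z=0\ \text{ on }\partial\Omega\times(0,T),\qquad z(\cdot,0)=z_0
\]
has two different nonnegative weak solutions. If $m>2$, the matrix $A$ can be chosen symmetric.
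\end{theorem}

The proof exploits the fact that fast oscillations of $A$ make the effective conductivity depend on $\beta(v)$. For our symmetric matrices it can grow almost like $\beta^2$. The flux carried by a profile $v=\lambda x$ then behaves almost like $\lambda^{2/m-1}$, which decreases in $\lambda$ exactly when $m>2$.

Thus for $d\ge2$ the power equation has the uniqueness property for all matrices \eqref{ell} only if it is linear, while the Stefan problem always has it. We do not decide two special cases of the power equation: symmetric $A$ with $m=2$, and $d=1$ with $m\ge2$.

\section{Preliminary Results}\label{s:pre}
In this section and in Sections~\ref{s:kato} and \ref{s:uniq} we assume (S), or (P$_m$) with $m<2$. In both cases $\beta^2$ is locally integrable. Constants $C$ may depend on the solutions.

By \eqref{weak}, a weak solution has a representative which is weakly continuous in $L_2(\Omega)$, with $z(0)=z_0$ and
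\begin{equation}\label{slice}
\int_\Omega(z(t)-z(s))\zeta=-\int_s^t\!\!\int_\Omega A\nabla v\cdot\nabla\zeta,\qquad\zeta\in V.
\end{equation}
For a Lipschitz function $h$ we put $B_h(z)=\int_0^zh(\phi(r))\,dr$.

\begin{lemma}\label{renorm}
{\rm(i)} For $\varphi\in\m T$, and for all $\varphi\in\m T_1$ if $h(0)=0$,
\[
\int_D\big(-B_h(z)\varphi_t+A\nabla v\cdot\nabla(h(v)\varphi)\big)=0.
\]
{\rm(ii)} Let $M=\|v\|_{L_\infty}$. For every Borel function $g\ge0$,
\[
\int_Dg(v)|\nabla v|^2\le C\int_{-M}^Mg(r)\,dr .
\]
\end{lemma}
\begin{proof}
(i) By linearity we may assume that $h$ is nondecreasing and $\varphi\ge0$. Then $B_h$ is convex, so
\begin{equation}\label{convex}
B_h(z(t))-B_h(z(t\mp\ep))\le h(v(t))\big(z(t)-z(t\mp\ep)\big).
\end{equation}
Multiply by $\varphi(t)/\ep$, use \eqref{slice} with $\zeta=h(v(t))\varphi(t)$, integrate in $t$ and let $\ep\to0$. The two signs give opposite inequalities.

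(ii) By monotone convergence we may take $g$ bounded and supported in $[-M,M]$. Apply (i) to $h(v)=\int_0^vg$ and to cutoffs $\varphi=\tau(t)$ increasing to $1$, with $\|\tau'\|_{L_1}=2$. It remains to note that $|B_h(z)|\le\|z\|_{L_\infty}\|g\|_{L_1}$.
\end{proof}

\begin{lemma}\label{chain}
Let $\psi=(\psi_1,\dots,\psi_n)$, where $\psi_i\in\m W$ and $\partial_t\psi_i=\dv F_i+g_i$. Let $\eta\in C^2(\R^n)$ have partial derivatives $\eta_i$. Then
\[
-\int_D\eta(\psi)\varphi_t=\sum_i\int_D\big(g_i\,\eta_i(\psi)\varphi-F_i\cdot\nabla(\eta_i(\psi)\varphi)\big)
\]
for $\varphi\in\m T$, and for all $\varphi\in\m T_1$ if $\nabla\eta(0)=0$. In particular, $\eta(\psi)\in\m W$ if $\eta(0)=0$.
\end{lemma}
\begin{proof}
Test $\partial_t[\psi_i]_\ep=\dv[F_i]_\ep+[g_i]_\ep$ with $\eta_i([\psi]_\ep)\varphi$ and sum over $i$. On the time support of $\varphi$, the averages $[\psi_i]_\ep$ stay bounded and converge to $\psi_i$ in $L_2(H^1)$. Also $[F_i]_\ep\to F_i$ in $L_2$ and $[g_i]_\ep\to g_i$ in $L_1$. Hence we may let $\ep\to0$.
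\end{proof}

Define the sensible heat and the flux in the phase $I_j$, and the latent heat at $v^j$, by
\[
Y^j=\int_0^v\one_{I_j}(r)\beta(r)\,dr,\qquad P^j=\one_{\{v\in I_j\}}A\nabla v,\qquad \chi^j=\int_0^z\one_{\{\phi(r)=v^j\}}\,dr .
\]
The functions $Y^j$ and $\chi^j$ are nondecreasing in $z$, and their sum is $z$. Hence, for two solutions,
\begin{equation}\label{split}
(z_1-z_2)^+=\sum_{j=0}^J(Y_1^j-Y_2^j)^++\sum_{j=1}^J(\chi_1^j-\chi_2^j)^+ .
\end{equation}

From now on we fix two weak solutions, indexed by $i=1,2$. By Lemma~\ref{renorm}(ii), the nonnegative functions
\[
\mu^{j,\pm}_{i,\delta}=\delta^{-1}\one_{\{0<\pm(v_i-v^j)<\delta\}}\,A\nabla v_i\cdot\nabla v_i
\]
are bounded in $L_1(D)$ uniformly in $\delta$. We choose a net $\delta\to0$ along which all of them converge weakly-$*$ in the dual of $L_\infty(D)$.

By Gelfand's theorem there are a compact space $K$ and an isometric algebra isomorphism $f\mapsto\hat f$ of $L_\infty(D)$ onto $C(K)$. It preserves inequalities and commutes with composition by continuous functions. The limits are therefore finite nonnegative Radon measures $\mu_i^{j,\pm}$ on $K$. We write $\langle\nu,f\rangle=\int_K\hat f\,d\nu$ and put
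\[
\lambda_i^j=\mu_i^{j+1,-}-\mu_i^{j,+},\qquad\mu_i^{0,+}=\mu_i^{J+1,-}=0,\qquad \mu=\sum_{i,j,\pm}\mu_i^{j,\pm}.
\]
Passing to $K$ lets us treat the temperatures as continuous functions. Identity \eqref{latent} below is the Stefan condition.

\begin{lemma}\label{eqs}
For $\varphi\in\m T$,
\begin{align}
-\int_D\chi_i^j\varphi_t&=\langle\mu_i^{j,+}-\mu_i^{j,-},\varphi\rangle,\label{latent}\\
\int_D(-Y_i^j\varphi_t+P_i^j\cdot\nabla\varphi)&=\langle\lambda_i^j,\varphi\rangle.\label{sensible}
\end{align}
Fix $j$, omit it from the notation, and let $Y=(Y_1,Y_2)$. If $\eta\in C^2(\R^2)$, $\nabla\eta(0)=0$ and $\varphi\in\m T_1$, then
\begin{equation}\label{entropy}
\int_D\Big(-\eta(Y)\varphi_t+\sum_i\eta_i(Y)P_i\cdot\nabla\varphi+Q_\eta\varphi\Big)=\sum_i\langle\lambda_i,\eta_i(Y)\varphi\rangle,
\end{equation}
where $Q_\eta=\sum_{i,l}\eta_{il}(Y)\,P_i\cdot\nabla Y_l$.
\end{lemma}
\begin{proof}
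Apply Lemma~\ref{renorm}(i) with $h(v)=(1-|v-v^j|/\delta)^+$. As $\delta\to0$, $B_h(z_i)\to\chi_i^j$ uniformly. Also $h(v_i)\nabla v_i\to0$ in $L_2$, because $\nabla v_i=0$ a.e. on $\{v_i=v^j\}$. This gives \eqref{latent}.

Next take $h(v)=\min\{1,\delta^{-1}\operatorname{dist}(v,\R\setminus I_j)\}$. Since $h\beta$ is locally bounded, $Y_{i,\delta}=B_h(z_i)=\int_0^{v_i}h\beta$ is a Lipschitz function of $v_i$. By Lemma~\ref{renorm}(i) it belongs to $\m W$, and for small $\delta$
\[
\partial_tY_{i,\delta}=\dv(h(v_i)A\nabla v_i)+\mu_{i,\delta}^{j+1,-}-\mu_{i,\delta}^{j,+}.
\]
We have $Y_{i,\delta}\to Y_i$ uniformly and $h(v_i)A\nabla v_i\to P_i$ in $L_2$. Lemma~\ref{renorm}(ii) with $g=\beta^2$ shows that $\nabla Y_{i,\delta}\to\nabla Y_i$ in $L_2$. The limit of the last equation is \eqref{sensible}. Applying Lemma~\ref{chain} before taking the limit gives \eqref{entropy}.
\end{proof}

\begin{lemma}\label{diffuse}
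If $\psi\in\m W$ and $0\le\tau\in C_c^\infty(0,T)$, then $\langle\mu,\tau\,|[\psi]_\ep-\psi|\rangle\to0$ as $\ep\to0$.
\end{lemma}
\begin{proof}
Let $e=[\psi]_\ep-\psi$. For $t$ near the support of $\tau$, the function $e$ is uniformly bounded and tends to $0$ in $L_2(H^1)$. Moreover $e_t=\dv F_\ep+g_\ep$, with $F_\ep\to0$ in $L_2$ and $g_\ep\to0$ in $L_1$.

Consider $\mu_i^{j,+}$; the other sign is analogous. Fix a small $\delta_0$. For $\delta<\delta_0$ let $h$ be zero outside $(v^j,v^j+2\delta_0)$, equal to $1$ on $[v^j+\delta,v^j+\delta_0]$, and affine on the two remaining intervals. Then $X=B_h(z_i)$ satisfies
\[
X_t=\dv(h(v_i)A\nabla v_i)-\mu^{j,+}_{i,\delta}+g_0,
\]
where $g_0\in L_1$ does not depend on $\delta$. By Lemma~\ref{renorm}(ii), $X$ is bounded in $L_\infty\cap L_2(V)$ uniformly in $\delta$. Lemma~\ref{chain}, applied to the product $e^2X$, gives
\[
\int_D\tau e^2\mu_{i,\delta}^{j,+}=\int_D\tau'e^2X+\int_D\tau\big(e^2g_0+2eXg_\ep-F_\ep\cdot\nabla(2eX)-h(v_i)A\nabla v_i\cdot\nabla e^2\big).
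\]
The right side tends to $0$ with $\ep$, uniformly in $\delta$. Hence $\langle\mu,\tau e^2\rangle\to0$, and the Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{lemma}\label{initial}
A weak solution satisfies $z(t)\to z_0$ in $L_1(\Omega)$ as $t\to0$ outside a null set.
\end{lemma}
\begin{proof}
Put $z(t)=z_0$ for $t<0$, $v_0=\phi(z_0)$ and $B(z)=\int_0^z\phi$. Integrate \eqref{convex}, with $h(v)=v$ and the upper sign, over $\Omega\times(0,s)$, divide by $\ep$ and let $\ep\to0$. We get $\int_\Omega B(z(s))\le\int_\Omega B(z_0)$ for a.e. $s$. By weak continuity,
\[
\int_\Omega\big(B(z(s))-B(z_0)-v_0(z(s)-z_0)\big)\to0 .
\]
The integrand equals $\int_{z_0}^{z(s)}(\phi(r)-v_0)\,dr\ge0$. Since $\phi$ is uniformly continuous on bounded sets, it follows that $v(s)\to v_0$ in measure. So each $Y^j(s)$ converges in $L_1(\Omega)$.

By \eqref{latent}, $\chi^j_t$ is a finite measure on $D$. Since $\|\chi^j(t)-\chi^j(s)\|_{L_1}\le|\chi^j_t|(\Omega\times[s,t])$ for a.e. $s<t$, each $\chi^j(s)$ converges as well. Thus $z(s)$ has a strong limit, and it equals the weak limit $z_0$.
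\end{proof}

\section{Proofs of the Main Results}
\subsection{$L_1$-estimate within One Phase}\label{s:kato}
Fix $j$ and put $W=Y_1^j-Y_2^j$, $P=P_1^j-P_2^j$ and $\lambda=\lambda_1^j-\lambda_2^j$. Let $u_i$ be the truncation of $v_i$ to $\overline{I_j}$. Then $P=A\nabla(u_1-u_2)$, so $P=0$ a.e. on $\{W=0\}$.

\begin{lemma}\label{kato}
Under the hypotheses of Theorem~\ref{T1} or Theorem~\ref{T2}, every nonnegative $\varphi\in\m T_1$ satisfies
\begin{equation}\label{K}
\int_D\big(-W^+\varphi_t+\one_{\{W>0\}}P\cdot\nabla\varphi\big)\le\int_{\{\hat W>0\}}\hat\varphi\,d\lambda .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Case {\rm(S)}.} Extend $\beta|_{I_j}$ to $\overline{I_j}$ by continuity, and use \eqref{entropy} with $\eta=\int_0^{Y_1-Y_2}S(r/\ep)\,dr$. Since $|\beta(u_1)-\beta(u_2)|\le C|W|$,
\begin{align*}
Q_\eta&=\ep^{-1}S'(W/\ep)\,A\nabla(u_1-u_2)\cdot\big(\beta(u_1)\nabla u_1-\beta(u_2)\nabla u_2\big)\\
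&\ge-C\,\one_{\{0<W<\ep\}}|\nabla(u_1-u_2)|\,|\nabla u_2| .
\end{align*}
The last function tends to $0$ in $L_1(D)$. Dominated convergence on $D$ and on $K$ gives \eqref{K}.

\smallskip
\emph{Case {\rm(P$_m$)}.} We treat the phase $v>0$, where $Y_i=(v_i^+)^{1/m}$. For the phase $v<0$ one uses $\eta(-Y_2,-Y_1)$ in place of the function $\eta$ below. The value $m=1$ falls under (S), so let $\nu=|m-1|\in(0,1)$.

Put $\sigma_i=mY_i^{m-1}$, $p_i=\nabla Y_i$ and $\|p\|^2=Ap\cdot p$. Where $Y_1,Y_2>0$, the symmetry of $A$ gives
\[
Q_\eta=\eta_{11}\sigma_1\|p_1\|^2+\eta_{12}(\sigma_1+\sigma_2)Ap_1\cdot p_2+\eta_{22}\sigma_2\|p_2\|^2 .
\]
If $\eta$ is convex, then
\begin{equation}\label{lower}
Q_\eta\ge-|\eta_{12}|(\sqrt{\sigma_1}-\sqrt{\sigma_2})^2\|p_1\|\,\|p_2\| ,
\end{equation}
and $Q_\eta\ge0$ provided that
\begin{equation}\label{disc}
4\sigma_1\sigma_2(\eta_{11}\eta_{22}-\eta_{12}^2)\ge(\sigma_1-\sigma_2)^2\eta_{12}^2 .
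\end{equation}
Almost everywhere on $\{Y_i=0\}$ we have $p_i=P_i=0$, so $Q_\eta\ge0$ there for every smooth convex $\eta$.

\emph{Step 1: choice of $\eta$.} For small $\kappa\in(0,1-\nu)$ and $0<r<1$ define
\[
\xi(r)=1+r^{-\nu},\qquad\ell(r)=\int_r^1(1-\kappa\xi),\qquad G(r)=\exp\Big(-\int_0^r\frac{1}{\ell}\Big).
\]
With $C_\nu=1+(1-\nu)^{-1}$ we have
\begin{equation}\label{ellb}
(1-C_\nu\kappa)(1-r)\le\ell(r)\le(1-\kappa)(1-r).
\end{equation}
Hence $(1-r)^{1/(1-C_\nu\kappa)}\le G\le(1-r)^{1/(1-\kappa)}$. Thus $G'=-G/\ell$ is continuous on $[0,1]$, is bounded uniformly in $\kappa$, and vanishes at $r=1$. On the quadrant $Y_1,Y_2\ge0$ put
\[
\eta=Y_1^{1+\kappa}G(Y_2/Y_1)\quad\text{if }Y_2<Y_1,\qquad\eta=0\quad\text{otherwise}.
\]
This function is $C^1$, and $|\nabla\eta|\le CY_1^\kappa$. As $\kappa\to0$,
\begin{equation}\label{limeta}
\eta\to(Y_1-Y_2)^+,\qquad\nabla\eta\to(1,-1)\,\one_{\{Y_1>Y_2\}}
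\end{equation}
at every point, with uniform bounds on bounded sets.

Let $r=Y_2/Y_1\in(0,1)$. From $G''=\kappa\xi G/\ell^2$ we find that $\eta_{22}>0$ and
\begin{align*}
\eta_{12}&=Y_1^{\kappa-1}(\kappa G'-rG'')=-Y_1^{\kappa-1}\kappa G\ell^{-2}(\ell+r\xi),\\
\eta_{11}\eta_{22}-\eta_{12}^2&=Y_1^{2\kappa-2}\big(\kappa(1+\kappa)GG''-\kappa^2G'^2\big)\ge Y_1^{2\kappa-2}\kappa^2G^2\ell^{-2}r^{-\nu}.
\end{align*}
So $\eta$ is convex. Since $(\sigma_1-\sigma_2)^2/(\sigma_1\sigma_2)=(1-r^\nu)^2r^{-\nu}$, condition \eqref{disc} follows from
\[
(1-r^\nu)(\ell+r\xi)\le2\ell .
\]
Now $\ell+r\xi\le1+r^{1-\nu}$, and
\[
\sup_{0<r<1}\frac{(1-r^\nu)(1+r^{1-\nu})}{2(1-r)}<1 .
\]
Indeed, this quotient is less than $1$ on $(0,1)$ and has the limits $1/2$ and $\nu$ at the ends. By \eqref{ellb}, condition \eqref{disc} therefore holds for all small $\kappa$. We also record that
\begin{equation}\label{mixed}
|Y_1-Y_2|\,|\eta_{12}|\le C\bar Y^\kappa,\qquad\bar Y=\max(Y_1,Y_2).
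\end{equation}

\emph{Step 2: smoothing.} Fix $\kappa$. Let $\eta^\ep(Y)=\int\eta(Y+\ep s)\varrho(s)\,ds$, where $\varrho$ is a smooth probability density supported in $\{0<s_1<s_2<1\}$. Then $\eta^\ep$ is smooth and convex on the closed quadrant, $\nabla\eta^\ep(0)=0$, and $\eta^\ep\to\eta$ in $C^1$ on bounded sets.

The bound \eqref{mixed} holds for $\eta^\ep$, uniformly in $\ep$. If $|Y_1-Y_2|\ge2\ep$, this follows by averaging \eqref{mixed}. Otherwise it follows from $|\eta^\ep_{12}|\le C\ep^{-1}(\bar Y+\ep)^\kappa$ and $|Y_1-Y_2|\le\min(2\ep,\bar Y)$.

Where $Y_1,Y_2>0$, let $r=\min(Y_1,Y_2)/\bar Y$. Then
\[
(\sqrt{\sigma_1}-\sqrt{\sigma_2})^2\le(1-r)r^{-\nu/2}\sqrt{\sigma_1\sigma_2},\qquad
\bar Y^{\kappa-1}=r^{(1-\kappa)/2}(Y_1Y_2)^{(\kappa-1)/2}.
\]
Since $\kappa+\nu<1$, \eqref{lower} and \eqref{mixed} bound the negative part of $Q_{\eta^\ep}$ by
\[
C\sum_iY_i^{\kappa-1}\sigma_i\|p_i\|^2\le C\sum_iv_i^{\kappa/m-1}|\nabla v_i|^2 .
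\]
This is integrable by Lemma~\ref{renorm}(ii). The negative part vanishes where $Y_1=Y_2$, by \eqref{lower}, and a.e. where $Y_1Y_2=0$. Elsewhere it tends to $0$ by Step 1. Hence it tends to $0$ in $L_1(D)$, and \eqref{entropy} yields
\[
\int_D\Big(-\eta(Y)\varphi_t+\sum_i\eta_i(Y)P_i\cdot\nabla\varphi\Big)\le\sum_i\langle\lambda_i,\eta_i(Y)\varphi\rangle .
\]
Let $\kappa\to0$ and use \eqref{limeta} on $D$ and on $K$. This proves \eqref{K}.
\end{proof}

\subsection{Uniqueness of the Weak Solution}\label{s:uniq}
We prove Theorems~\ref{T1} and \ref{T2} together. Fix $0\le\tau\in C_c^\infty(0,T)$. Write $W^j$ and $\lambda^j$ for the objects of Section~\ref{s:kato}, and put
\[
f^j=\chi_1^j-\chi_2^j,\qquad\nu^j=(\mu_1^{j,+}-\mu_1^{j,-})-(\mu_2^{j,+}-\mu_2^{j,-}).
\]
By the definitions,
\begin{equation}\label{cancel}
\sum_{j=0}^J\lambda^j+\sum_{j=1}^J\nu^j=0,\qquad\sum_{j=0}^J|\lambda^j|\le\mu .
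\end{equation}

\emph{Step 1: the multiplier.} Let $h(v)=\min\{1,\min_j|v-v^j|\}$ and $w=B_h(z_1)-B_h(z_2)$. Here $B_h(z_i)=\int_0^{v_i}h\beta$ is a strictly increasing Lipschitz function of $v_i$. So $w\in\m W$, and $w$ has the sign of $v_1-v_2$. Likewise $\hat w$ has the sign of $\hat v_1-\hat v_2$. For $\rho>0$ put
\[
\theta=\one_{\{z_1>z_2\}},\qquad\theta_-=S(w/\rho),\qquad\theta_+=1-S(-w/\rho).
\]
Then $\theta_-\le\theta\le\theta_+$. By Lemma~\ref{chain}, $\theta_-$ and $1-\theta_+$ belong to $\m W$.

Choose $\vartheta\in C_c^\infty(D)$ with $\|\vartheta-\theta\|_{L_1}\le\ep^2$, and let
\[
\theta_\ep=\min\{\max\{\vartheta,\theta_-\},\theta_+\},\qquad\psi=[\theta_\ep]_\ep .
\]
The function $\theta_\ep$ is a Lipschitz function of $(\vartheta,w)$ vanishing at the origin, so it lies in $L_2(0,T;V)$. Also $\|\theta_\ep-\theta\|_{L_1}\le\ep^2$. For small $\ep$ we have $\tau\psi\in\m T$, and $0\le[\theta_-]_\ep\le\psi\le[\theta_+]_\ep\le1$ on the support of $\tau$.

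\emph{Step 2: the latent heats.} We have $\theta=1$ where $f^j>0$ and $\theta=0$ where $f^j<0$. Therefore
\[
(f^j)^+(t)-(f^j)^+(t-\ep)\le\theta(t)\big(f^j(t)-f^j(t-\ep)\big).
\]
Multiply by $\tau(t)/\ep$ and integrate. Replacing $\theta$ by $\theta_\ep$ costs $O(\ep)$. The right side then becomes
\[
-\int_Df^j\,\partial_t[\tau\theta_\ep]_\ep=\langle\nu^j,[\tau\theta_\ep]_\ep\rangle
\]
by \eqref{latent}. Since $|[\tau\theta_\ep]_\ep-\tau\psi|\le C\ep$, we obtain
\begin{equation}\label{A1}
-\int_D(f^j)^+\tau'\le\langle\nu^j,\tau\psi\rangle+O(\ep).
\end{equation}

\emph{Step 3: the sensible heats.} We add three relations. The first is \eqref{K} with $\varphi=\tau(1-\psi)$. The second is \eqref{K} with the solutions interchanged and $\varphi=\tau\psi$. The third is the difference of the identities \eqref{sensible} with $\varphi=\tau\psi$. Since $W^-+W=W^+$ and $P=0$ a.e. on $\{W=0\}$, all derivatives of $\psi$ cancel. We are left with
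\[
-\int_D(W^j)^+\tau'\le\langle\lambda^j,\tau\psi\rangle+\int_K\hat\tau\Big((1-\hat\psi)\one_{\{\hat W^j>0\}}-\hat\psi\,\one_{\{\hat W^j<0\}}\Big)d\lambda^j .
\]
If $\pm\hat W^j>0$, then $\pm\hat w>0$. Moreover $\hat\theta_-=1$ on $\{\hat w\ge\rho\}$ and $\hat\theta_+=0$ on $\{\hat w\le-\rho\}$. Hence the sum over $j$ of the last integrals is at most
\begin{equation}\label{A2}
\|\tau\|_{L_\infty}\,\mu\big(\{0<|\hat w|<\rho\}\big)+\sum_\pm\big\langle\mu,\tau\,|[\theta_\pm]_\ep-\theta_\pm|\big\rangle .
\end{equation}

\emph{Step 4: summation.} Add the estimates of Steps 2 and 3 over $j$. By \eqref{cancel}, the terms $\langle\nu^j,\tau\psi\rangle$ and $\langle\lambda^j,\tau\psi\rangle$ cancel. In \eqref{A2} let $\ep\to0$, using Lemma~\ref{diffuse}, and then let $\rho\to0$. In view of \eqref{split},
\[
-\int_D(z_1-z_2)^+\tau'\le0 .
\]
So $\int_\Omega(z_1-z_2)^+dx$ is nonincreasing outside a null set of times. Lemma~\ref{initial} now gives \eqref{contr}.\hfill$\square$

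\subsection{Nonuniqueness of the Weak Solution}\label{s:non}
The notation of this section is independent of the previous proofs. We use the temperature $v=z^m$ and write
\[
\m Lv=\partial_tb(v)-\dv(A\nabla v),\qquad b(v)=v^q,\qquad q=1/m\ne1 .
\]
It is enough to work on $\Omega=(0,1)\times\mathbb T^{d-1}$, $\mathbb T=\R/2\pi\mathbb Z$, with coordinates $(x,y,y')$, where $y\in\mathbb T$. Indeed, embed $\mathbb T^{d-1}$ in $\R^d$ as a hypersurface and take normal coordinates in a collar. Replace the normal variable by the integral of the Jacobian along the normal, and rescale. This maps $\overline\Omega$ diffeomorphically, with constant Jacobian, onto a closed smooth domain in $\R^d$. Such a map preserves the form of the equation, uniform ellipticity and the symmetry of $A$.

Given functions $a>0$, $k\ge0$, $\alpha$ of $x$, a number $\omega>0$ and an integer $N\ge1$, put $s=Ny-N^2\omega t$ and
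\begin{equation}\label{matrix}
\begin{gathered}
A_{12}=k\cos(s+2\alpha),\qquad A_{21}=k\cos s,\\
A_{11}=a+\tfrac14(A_{12}+A_{21})^2,\qquad A_{22}=1 .
\end{gathered}
\end{equation}
The remaining entries are those of the identity matrix. Then
\[
A\xi\cdot\xi=a\xi_1^2+\big(\xi_2+\tfrac12(A_{12}+A_{21})\xi_1\big)^2+|\xi'|^2 .
\]
So \eqref{ell} holds, uniformly in $N$ and $\omega$, when $a$, $1/a$ and $k$ are bounded. The matrix is symmetric if $\alpha=0$. Define the effective conductivity and the effective operator by
\begin{gather*}
\m A(x,U)=a+\frac{k^2}2\sin^2\big(\arctan(\omega b'(U))-\alpha\big),\\
\m L_0U=\partial_tb(U)-(\m A(x,U)U_x)_x .
\end{gather*}
We divide the proof of Theorem~\ref{T3} into three lemmas.

\medskip
\noindent{\bf Lemma A.} \emph{Let $a,k,\alpha$ be smooth on a compact interval $L\subset(0,1)$, with $k=0$ near its ends. Let $U(x,t)$ be smooth and positive on $L\times[0,T]$. There are smooth functions $w_N(x,y,t)$, equal to $U$ near the ends of $L$, such that $w_N\to U$ and $\m Lw_N\to\m L_0U$ uniformly as $N\to\infty$.}

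\begin{proof}
Take $w_N=U+N^{-1}w_1(x,t,s)+N^{-2}w_2(x,t,s)$, with $w_1,w_2$ periodic in $s$. Let $\tan\sigma=\omega b'(U)$, $0<\sigma<\pi/2$. The terms of order $N$ in $\m Lw_N$ add up to
\[
-N\,\partial_s\big(\partial_sw_1+w_1\tan\sigma+kU_x\cos s\big).
\]
They vanish for $w_1=-kU_x\cos\sigma\sin(s+\sigma)$.

The leading part of the flux in the direction $x$ is $\Phi=A_{11}U_x+A_{12}\partial_sw_1$. Its mean over $s$ is
\[
\Big(a+\frac{k^2}2\cos^2\alpha-\frac{k^2}2\cos\sigma\cos(\sigma-2\alpha)\Big)U_x=\m A(x,U)U_x .
\]
Collecting the terms of order one, we get
\begin{gather*}
\m Lw_N=\m L_0U-\big(\partial_s^2w_2+\tan\sigma\,\partial_sw_2+R\big)+O(N^{-1}),\\
R=\partial_x(\Phi-\m AU_x)+\partial_s\Big(A_{21}\partial_xw_1+\frac\omega2b''(U)w_1^2\Big).
\end{gather*}
The function $R$ is a trigonometric polynomial in $s$ with mean zero. So there is a smooth $w_2$ with mean zero which makes the bracket vanish. Near the ends of $L$ we have $w_1=R=w_2=0$.
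\end{proof}

Let $\Delta(x)=\min(x,1-x)$.

\medskip
\noindent{\bf Lemma B.} \emph{There are $T>0$, a matrix $A\in C^\infty(\Omega\times[0,T])$ satisfying \eqref{ell}, symmetric if $m>2$, and functions $w^\pm\in C^\infty(\Omega\times[0,T])$ such that, for some $0<c_0<C_0$,}
\begin{equation}\label{bar}
\m Lw^-<0<\m Lw^+,\qquad c_0\Delta\le w^-\le C_0\Delta,\qquad c_0\Delta\le w^+\le C_0 .
\end{equation}
\emph{Moreover, $E(t)=\int_\Omega(b(w^-)-b(w^+))^+$ satisfies $E(t)>E(0)$ for $T/2\le t\le T$.}

\begin{proof}
\emph{Step 1: two stationary profiles.} Choose $\kappa\in(0,1/16]$ and put $c_\kappa=2(1-\kappa)(1-2\kappa)\ge3/2$. If $m>2$, then $2(1-q)>1$, and we take $\kappa$ so small that
\begin{equation}\label{two}
c_\kappa^{2(1-q)}>2(1+\kappa^2).
\end{equation}
Let $x_n=2^{-n}\kappa/8$ and $L_n=[x_{n+1},x_n]$ for $n\ge0$. Choose $\theta\in C^\infty(0,1)$, $0\le\theta\le1$, which vanishes on $[x_0,1)$ and near each $x_n$. We also require that $\theta=1$ on $L_n$ outside a set of length $\kappa x_{n+1}/2$. Put
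\[
\rho=1+\theta^2,\qquad J_\pm(x)=1\pm\kappa(1-x),\qquad U_0(x)=\int_0^x\rho\,\frac{J_-}{J_+}\quad(x\le\tfrac12).
\]
For $x\le x_0$ we have $\int_0^x\rho\ge(2-\kappa)x$ and $1-2\kappa\le J_-/J_+\le1$. For $x\le1/2$ we have $J_-/J_+\le1-\kappa/2$. Hence
\begin{equation}\label{U0}
c_\kappa x\le U_0(x)\le2x\quad(x\le x_0),\qquad U_0(\tfrac12)\le x_0+\tfrac12-\tfrac\kappa4<\tfrac12 .
\end{equation}

We choose the coefficients so that the profile $x$ carries the flux $J_+$, while the higher profile $U_0$ carries the smaller flux $J_-$. On $L_n$ put $\omega=\omega_n=\kappa/b'(x_{n+1})$ and
\[
\sigma_+=\arctan(\omega_nb'(x)),\qquad\sigma_-=\arctan(\omega_nb'(U_0)),\qquad G_\pm=\sin^2(\sigma_\pm-\alpha).
\]
Here $\alpha=0$ if $m>2$, and $\alpha=\sigma_-$ otherwise. The numbers $\tan\sigma_\pm$ lie in a compact subset of $(0,\infty)$ which does not depend on $n$. We claim that, for some $c>0$ and $\Lambda>2$ independent of $n$,
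\begin{equation}\label{G}
G_+\ge c,\qquad G_+\ge\Lambda G_- .
\end{equation}
If $m>2$, then $\tan\sigma_+\le\kappa$. So $G_+/G_-\ge(U_0/x)^{2(1-q)}/(1+\kappa^2)$, and \eqref{two}, \eqref{U0} apply. Otherwise $G_-=0$, and $\tan\sigma_-/\tan\sigma_+=(U_0/x)^{q-1}$ stays away from $1$. This proves \eqref{G}.

On $L_n$ define
\[
k=\theta\Big(\frac{2J_+}{\rho(G_+-G_-)}\Big)^{1/2},\qquad a=J_+\,\frac{G_+-\rho G_-}{\rho(G_+-G_-)} .
\]
For $x\ge x_0$ put $k=0$ and $a=J_+$. The same values occur near each $x_n$, so $a$ and $k$ are smooth on $(0,1)$. By \eqref{G} and $1\le\rho\le2$, the functions $a$, $1/a$ and $k$ are bounded. Direct substitution gives
\[
\m A(x,x)=J_+\quad\text{on }(0,1),\qquad\m A(x,U_0)U_0'=\frac{J_+}{\rho}\,U_0'=J_-\quad\text{on }(0,\tfrac12].
\]
Thus $U^+=x$ satisfies $\m L_0U^+=\kappa>0$, and $\m L_0U_0=-\kappa<0$ on $(0,1/2]$.

\emph{Step 2: a moving subsolution.} Extend $U_0$ smoothly so that $0<U_0<x$ on $[1/2,1)$, $U_0(1)=0$, and $J_+U_0'=x-2$ near $x=1$. Then $\m L_0U_0<0$ outside a compact subset of $(1/2,1)$.

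Choose a large function $0\le\zeta_2\in C_c^\infty(1/2,1)$ and a small nonzero function $0\le\zeta_1\in C_c^\infty(0,x_0)$ such that
\[
b'(U_0)(\zeta_1-\zeta_2)+\m L_0U_0<0\quad\text{on }(0,1).
\]
For small $T$, the function $U^-=U_0+t(\zeta_1-\zeta_2)$ is comparable to $\Delta$ and satisfies $\m L_0U^-<0$ for $0\le t\le T$. On $[1/2,1)$ it stays below $U^+$. On the support of $\zeta_1$ it lies above $U^+$. Therefore
\[
E_0(t)=\int_\Omega\big(b(U^-)-b(U^+)\big)^+
\]
is strictly increasing. Put $\gamma=E_0(T/2)-E_0(0)>0$.

\emph{Step 3: oscillations.} On $L_n$ define $A$ by \eqref{matrix} with $N=N_n$, and let $w^\pm$ be the functions of Lemma A built from $U^\pm$. The inequalities $\m L_0U^-<0<\m L_0U^+$ are strict on the compact set $L_n\times[0,T]$. So we can take $N_n$ so large that, on this layer,
\[
\m Lw^-<0<\m Lw^+,\qquad|w^\pm-U^\pm|\le\tfrac12U^\pm,\qquad|b(w^\pm)-b(U^\pm)|\le\frac{\gamma}{8|\Omega|}.
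\]
For $x\ge x_0$ put $A=\operatorname{diag}(J_+,1,\dots,1)$ and $w^\pm=U^\pm$. The pieces fit together smoothly, and \eqref{bar} holds. Finally $|E-E_0|\le\gamma/4$, so $E(t)\ge E(0)+\gamma/2$ for $t\ge T/2$.
\end{proof}

\noindent{\bf Lemma C.} \emph{Let $z_0=b(w^-(\cdot,0))$. The Dirichlet problem has nonnegative weak solutions $b(\overline v)$ and $b(\underline v)$ with datum $z_0$ such that}
\[
\overline v\ge w^-\quad\text{\emph{a.e. in }}D,\qquad\int_\Omega\big(b(\underline v)-b(w^+)\big)^+\le E(0)\quad\text{\emph{for a.e. }}t .
\]

\begin{proof}
Let $\Omega_\delta=\{\Delta>\delta\}$ and $c\in\{c_0,C_0\}$. Consider the problem
\[
\m Lv=0\ \text{ in }\Omega_\delta\times(0,T),\qquad v=c\delta\ \text{ on }\partial\Omega_\delta\times(0,T),\qquad v(\cdot,0)=w^-(\cdot,0).
\]
The data lie in $[c_0\delta,C_0]$, where $b$ is smooth and $b'>0$. So the problem is uniformly parabolic. It has a finite energy solution $v_{\delta,c}$ with values in the same interval \cite{LSU,AL}.

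Let $v_1$ be a subsolution and $v_2$ a supersolution, both with values in this interval, and let $v_1\le v_2$ on the lateral boundary. Test the difference of the inequalities with $S((b(v_1)-b(v_2))/\ep)$ and estimate as in Case (S) of Lemma~\ref{kato}. This shows that $\int_{\Omega_\delta}(b(v_1)-b(v_2))^+$ is nonincreasing. By \eqref{bar} we conclude that
\begin{equation}\label{approx}
v_{\delta,C_0}\ge w^-\ \text{ in }\Omega_\delta\times(0,T),\qquad\int_{\Omega_\delta}\big(b(v_{\delta,c_0})-b(w^+)\big)^+\le E(0).
\end{equation}

Write $v_\delta=v_{\delta,c}$ and extend it by the constant $c\delta$. Testing with $v_\delta-c\delta$ shows that this function is bounded in $L_2(0,T;H^1_0(\Omega))$. By the equation, $\partial_tb(v_\delta)$ is bounded in $L_2(0,T;H^{-1}(\Omega'))$ for each $\Omega'\Subset\Omega$. Hence, along a subsequence, $v_\delta-c\delta$ converges weakly in $L_2(0,T;H_0^1(\Omega))$ to some $v\ge0$. By the Aubin--Lions lemma we may also assume that $b(v_\delta)$ converges strongly in each $L_2(0,T;H^{-1}(\Omega'))$. It follows that
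\[
\int_D\zeta\,(b(v_\delta)-b(v))(v_\delta-v)\to0\qquad\text{for all }\zeta\in C_c^\infty(\Omega).
\]
Since $b$ is strictly increasing, $v_\delta\to v$ in measure.

So $b(v)$ satisfies \eqref{weak} for test functions with compact support in space, and by density for all test functions. Let $\overline v$ be the limit for $c=C_0$ and $\underline v$ the limit for $c=c_0$. The inequalities \eqref{approx} pass to the limit.
\end{proof}

By Lemmas B and C, for a.e. $t\in(T/2,T)$,
\[
\int_\Omega\big(b(\overline v)-b(w^+)\big)^+\ge E(t)>E(0)\ge\int_\Omega\big(b(\underline v)-b(w^+)\big)^+ .
\]
Hence $\overline v\ne\underline v$. This proves Theorem~\ref{T3}.\hfill$\square$

\begin{thebibliography}{99}
\bibitem{AP} U. G. Abdulla, B. Poggi, Optimal control of the multiphase Stefan problem, Appl. Math. Optim. 80 (2019), 479--513.
\bibitem{AL} H. W. Alt, S. Luckhaus, Quasilinear elliptic-parabolic differential equations, Math. Z. 183 (1983), 311--341.
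\bibitem{Art} M. Artola, Sur une classe de probl\`emes paraboliques quasi-lin\'eaires, Boll. Un. Mat. Ital. B (6) 5 (1986), 51--70.
\bibitem{Bam} A. Bamberger, \'Etude d'une \'equation doublement non lin\'eaire, J. Funct. Anal. 24 (1977), 148--155.
\bibitem{BP} D. Blanchard, A. Porretta, Stefan problems with nonlinear diffusion and convection, J. Differential Equations 210 (2005), 383--428.
\bibitem{BS} V. B\"ogelein, M. Strunk, A comparison principle for doubly nonlinear parabolic partial differential equations, Ann. Mat. Pura Appl. 203 (2024), 779--804.
\bibitem{BC} H. Brezis, M. G. Crandall, Uniqueness of solutions of the initial-value problem for $u_t-\Delta\varphi(u)=0$, J. Math. Pures Appl. 58 (1979), 153--163.
\bibitem{BPo} H. Brezis, A. C. Ponce, Kato's inequality when $\Delta u$ is a measure, C. R. Math. Acad. Sci. Paris 338 (2004), 599--604.
\bibitem{Car} J. Carrillo, Entropy solutions for nonlinear degenerate problems, Arch. Ration. Mech. Anal. 147 (1999), 269--361.
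\bibitem{CJM} G. Chmaycem, M. Jazar, R. Monneau, A new contraction family for porous medium and fast diffusion equations, Arch. Ration. Mech. Anal. 221 (2016), 805--815.
\bibitem{DiB} E. DiBenedetto, Continuity of weak solutions to certain singular parabolic equations, Ann. Mat. Pura Appl. 130 (1982), 131--176.
\bibitem{DGV} E. DiBenedetto, U. Gianazza, V. Vespri, \emph{Harnack's Inequality for Degenerate and Singular Parabolic Equations}, Springer, 2012.
\bibitem{Ev} L. C. Evans, The perturbed test function method for viscosity solutions of nonlinear PDE, Proc. Roy. Soc. Edinburgh Sect. A 111 (1989), 359--375.
\bibitem{Kam} S. L. Kamenomostskaya, On Stefan's problem, Mat. Sb. 53 (1961), 489--514.
\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'ceva, \emph{Linear and Quasilinear Equations of Parabolic Type}, Amer. Math. Soc., 1968.
\bibitem{Ole} O. A. Oleinik, A method of solution of the general Stefan problem, Dokl. Akad. Nauk SSSR 135 (1960), 1054--1057.
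\bibitem{Otto} F. Otto, $L^1$-contraction and uniqueness for quasilinear elliptic-parabolic equations, J. Differential Equations 131 (1996), 20--38.
\bibitem{PV} F. Paiano, B. Velichkov, An elliptic regularization approach to the Stefan problem, arXiv:2606.00885 (2026).
\bibitem{PPP} F. Petitta, A. C. Ponce, A. Porretta, Diffuse measures and nonlinear parabolic equations, J. Evol. Equ. 11 (2011), 861--905.
\bibitem{Tay} G. I. Taylor, Dispersion of soluble matter in solvent flowing slowly through a tube, Proc. Roy. Soc. London Ser. A 219 (1953), 186--203.
\end{thebibliography}
\end{document}
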